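\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{question}[thm]{Question}

\newcommand\Z{{\mathbb Z}}
\newcommand\E{{\mathbb E}}
\newcommand\Prob{{\mathbb P}}
\newcommand\bg{{\mathbf g}}

\begin{document}
\title{The Gupta--Sidki Groups Have Intermediate Growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We prove that the infinite $p$-groups constructed by Gupta and Sidki
  in 1983 have intermediate word growth, for every odd prime $p$. More
  generally, every torsion GGS group acting on the $p$-regular rooted
  tree has intermediate growth. The torsion hypothesis cannot be
  removed.

  The proof is an entropy argument. Exponential growth would produce
  independent random elements whose product suffers no cancellation at
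  any level of the tree. An energy estimate on the boundary of the tree
  shows that such elements have too little entropy.
\end{abstract}
\maketitle

\section{Introduction}

Two examples lie at the origin of the theory of branch groups:
Grigorchuk's $2$-group, and the $p$-groups of Gupta and
Sidki~\cite{gupta-sidki}. They are also the main examples behind the
thinned rings of Sidki~\cite{sidki} and the branch algebras of
Bartholdi~\cite{bartholdi}. It is shown in~\cite{bartholdi} that the
tree enveloping algebras of these groups have polynomially bounded
growth, and lower bounds of the form $\exp(n^\alpha)$ are given there
for the growth of the groups themselves.

The situation for upper bounds is very uneven. Grigorchuk's group was
the first known group of \emph{intermediate growth}, that is, of growth
faster than every polynomial and slower than every
exponential~\cite{grigorchuk}. Its growth exponent is now
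known~\cite{erschler-zheng}. For the Gupta--Sidki groups it has
remained open, as far as we know, whether the growth is exponential;
see~\cite{bartholdi-pochon,francoeur}. We settle this question.

Let $p$ be an odd prime, let $X=\Z/p\Z$, and let
$e=(e_1,\dots,e_{p-1})$ be a non-zero vector over $\Z/p\Z$. The
\emph{GGS group} with defining vector $e$ is the group
$G=\langle a,b\rangle$ of automorphisms of the tree $X^*$, where $a$
adds $1$ to the first digit of a vertex, and $b$ fixes the first digit
and acts on the $p$ subtrees as
\[b=(b,a^{e_1},\dots,a^{e_{p-1}}).\]
It is infinite, and it is a torsion group precisely when $\sum e_x=0$;
see~\cite{bgs} for background. The Gupta--Sidki groups correspond to
$e=(1,-1,0,\dots,0)$.

\begin{thm}\label{thm:main}
  If $e_1+\dots+e_{p-1}=0$, then $G$ has intermediate growth. In
  particular, the Gupta--Sidki $p$-group has intermediate growth for
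  every odd prime $p$.
\end{thm}

Some hypothesis on $e$ is necessary: if $e$ is constant, then $G$
contains a non-abelian free monoid (Proposition~\ref{prop:constant}).
For $p=3$ every defining vector reduces, by rescaling and by the
symmetry $x\mapsto-x$ of $X$, to $(1,0)$, $(1,-1)$ or $(1,1)$. The
first gives the Fabrykowski--Gupta group, whose growth is known to be
intermediate~\cite{fabrykowski-gupta,bartholdi-pochon}. The other two
are the ternary examples of~\cite{bartholdi}. We therefore obtain:

\begin{cor}\label{cor:ternary}
  A GGS group on the ternary tree has exponential growth if its
  defining vector is constant, and intermediate growth otherwise.
\end{cor}

Upper bounds on growth are usually obtained by showing that every long
word undergoes a definite amount of cancellation when it is decomposed
along the tree~\cite{grigorchuk,grigorchuk:p,bartholdi-sunic}, or of
backtracking on a Schreier graph that looks like a
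line~\cite{nekrashevych,bnz}. The slowest intermediate growth presently
known is that of~\cite{threequarters}. Bartholdi and
Pochon~\cite{bartholdi-pochon} and Francoeur~\cite{francoeur} showed
that it suffices to bound the number of \emph{incompressible} elements,
those that never undergo cancellation. They do so, for other groups, by
examining the possible shapes of such elements. We start from their
reduction, but we do not describe the incompressible elements, nor even
decide whether there are infinitely many of them.

In outline, the argument runs as follows. If incompressible elements
are exponentially numerous, we choose one at random and cut it into
long blocks. The information shared by the blocks is negligible
compared with their length. It is divided among very many subtrees, so
that on a typical small subtree the blocks are conditionally almost
independent. For independent blocks, consider the probability that a
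given boundary point has already been moved to the singular point of
$b$. This function has to be almost invariant under the quotient of two
typical values of the next block. Because $G$ is torsion, a power of
such a quotient rotates many subtrees. In doing so it mixes points
that have been used with points that are still to be used, and this
contradicts the invariance.

Our \emph{sites} form the inverted orbits of Bartholdi and
Erschler~\cite{bartholdi-erschler}, and the use of germs in questions
of growth goes back to Erschler~\cite{erschler}. Obtaining
independence by conditioning and the chain rule is a familiar device of
information theory; see for instance~\cite{raghavendra-tan}. Our proof
uses compactness, and gives no explicit subexponential bound.

\subsection{Plan}
Section~\ref{sec:groups} collects what we need on words and germs, and
reproves the reduction to incompressible elements.
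Section~\ref{sec:chains} cuts such elements into blocks, at a suitable
scale. Section~\ref{sec:entropy} bounds the entropy of a sequence of
blocks. Section~\ref{sec:growth} deduces Theorem~\ref{thm:main} and
treats the constant vector.

\subsection{Notation}
As in~\cite{bartholdi}, groups act on the right, and $g@v$ is the
section of $g$ at the vertex $v$. Thus $(vu)^g=v^gu^{g@v}$ and
$(gg')@v=(g@v)(g'@v^g)$. The \emph{activity} $\rho(g)\in\Z/p\Z$ is
defined by $x^g=x+\rho(g)$ for $x\in X$. We set $e_0=0$ and
$\delta=1/(2p)$.

Random variables take finitely many values, and outcomes of probability
zero are discarded. Shannon entropy is denoted by $H$, and logarithms
without subscript are natural. Except in \S\ref{ss:constant}, we assume
$\sum e_x=0$.

\section{Groups acting on trees}\label{sec:groups}
\subsection{Words and sites}\label{ss:words}
Let $Y$ be the set of infinite sequences $y=y_1y_2\dots$ over $X$ with
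finitely many non-zero digits, and let $o=000\dots\in Y$. The group $G$
acts on $Y$. The set $vY$ is the \emph{cone} of the vertex $v$. It
contains the $p$-element set $vXo=\{vxo:x\in X\}$.

The \emph{neighbours of $y$ at level $i\ge1$} are the vertices
\[y_1\dots y_{i-1}(y_i+c)\quad\text{with }e_c\neq0.\]
The cones of the neighbours of $y$, at all levels, are pairwise
disjoint. Every section of $g\in G$ acts on $X$ by a translation, so
$g$ maps the neighbours of $y$ to those of $y^g$.

A \emph{word} of length $|w|=n$ is an expression
\[w=a^{\alpha_0}b^{\beta_1}a^{\alpha_1}\cdots b^{\beta_n}a^{\alpha_n},
\qquad\alpha_i,\beta_i\in\Z/p\Z,\quad\beta_i\neq0.\]
Only the $n$ factors $b^{\beta_i}$ are called its \emph{letters}. For
$g\in G$, let $|g|$ be the minimal length of a word representing $g$.
The \emph{site} of a letter is the point $y\in Y$ that is mapped to $o$
by the part of $w$ preceding that letter. Passing to a subword moves
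all sites by the same element of $G$.

The word $w@x$ is obtained from $w$ as follows. Delete the powers of
$a$, keep the letters whose site lies in $xY$, and replace every other
letter $b^\beta$, with site $y$, by $a^{\beta e_{x-y_1}}$. If $w$
represents $g$, then $w@x$ represents $g@x$. By iteration we obtain
words $w@v$ for all $v\in X^*$. The letters of $w@v$ are those of $w$
with site in $vY$, in the same order, and the site $vy$ becomes $y$.

Two consecutive letters have the same site if the exponent $\alpha_i$
between them vanishes. Otherwise their sites have different first
digits. In particular,
\begin{equation}\label{eq:half}
  |w@x|-1\le\tfrac12(|w|-1)\qquad\text{if }\alpha_1,\dots,\alpha_{n-1}\neq0.
\end{equation}

\subsection{Germs}
For $g\in G$ and $y\in Y$ there is a unique $\Phi(g,y)\in\Z/p\Z$ such
that
\[g@(y_1\dots y_i)=b^{\Phi(g,y)}\quad\text{for all large }i.\]
Indeed this holds for $a$ and $b$, and it passes to products, with
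\begin{equation}\label{eq:cocycle}
  \Phi(gg',y)=\Phi(g,y)+\Phi(g',y^g).
\end{equation}
In any word for $g$, the exponents of the letters with site $y$ add up
to $\Phi(g,y)$. Hence the set $\Lambda(g)=\{y:\Phi(g,y)\neq0\}$ has at
most $|g|$ elements. We also have $\Lambda(g^{-1})=\Lambda(g)^g$, and
\begin{equation}\label{eq:activity}
  \rho(g@x)=\sum_{y\in Y}e_{x-y_1}\Phi(g,y).
\end{equation}

Let us recall why $G$ is torsion. We argue by induction on $|g|$,
treating first the case $\rho(g)=0$. If $|g|\le1$, then $g$ is
conjugate to a power of $b$. If $|g|\ge2$, then all $g@x$ are shorter
than $g$, by~\eqref{eq:half}. In the case $\rho(g)\neq0$, each $g^p@x$
is the product of all the $g@x'$ in some order. It has length at most
$|g|$, and activity $0$ by~\eqref{eq:activity}, so the first case
applies to it.

\begin{lem}\label{lem:germ}
  Let $U\neq U'$ be elements of $G$ with the same activity, and set
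  $k=U'U^{-1}$. Then there are $y\in\Lambda(U)\cup\Lambda(U')$ and
  $r\ge1$ such that $k^r$ fixes $y$ and $\Phi(k^r,y)\neq0$.
\end{lem}
\begin{proof}
  Choose a shortest vertex at which the section of $k$ has non-zero
  activity. It is not the root, so we may write it $ux$ with $x\in X$.
  The element $k$ fixes all vertices of that level.
  By~\eqref{eq:activity} applied to $k@u$, the sum of $\Phi(k,\cdot)$
  over some cone $ux'Y$ is non-zero.

  This cone is a union of orbits of $k$, which are finite because $G$
  is torsion. So the sum of $\Phi(k,\cdot)$ over one such orbit $O$ is
  non-zero. Put $r=\#O$. By~\eqref{eq:cocycle}, that sum equals
  $\Phi(k^r,y)$ for every $y\in O$. Finally
  $\Phi(k,y)=\Phi(U',y)-\Phi(U,y^k)$, so $O$ meets
  $\Lambda(U)\cup\Lambda(U')$.
\end{proof}

\subsection{Incompressible elements}
A word is \emph{incompressible} if its letters have distinct sites.
This property passes to subwords, sections and inverses, and it implies
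the hypothesis of~\eqref{eq:half}. An element $g$ is
\emph{incompressible} if it is represented by such a word, or
equivalently if $\#\Lambda(g)=|g|$. In that case $\Lambda(g)$ is the
set of sites of the word, and $|g@v|=\#(\Lambda(g)\cap vY)$. The first
letter of any word has its site in $Xo$. So, for incompressible $g$,
\begin{equation}\label{eq:first}
  \text{if $\Lambda(g)$ meets $vY$, then it meets $vXo$.}
\end{equation}

Let $I_n$ be the set of incompressible elements of length $n$. Since
$I_{m+n}\subseteq I_mI_n$, we may define
\[h=\lim_{n\to\infty}\frac{\log\#I_n}n=\inf_{n\ge1}\frac{\log\#I_n}n,\]
with $h=-\infty$ if some $I_n$ is empty. The following is a case of the
criteria of~\cite{bartholdi-pochon,francoeur}.

\begin{prop}\label{prop:reduction}
  If $h\le0$, then $G$ has subexponential growth.
\end{prop}
\begin{proof}
  Set $f(n)=\#\{g:|g|\le n\}\le p^{2n+1}$ and
  $\omega=\lim\frac1n\log f(n)$. It suffices to show $\omega=0$. Given
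  $\varepsilon\in(0,1)$, choose $m\ge1/\varepsilon$ with
  $\#I_m\le\exp(\varepsilon m)$. Choose $i$ such that distinct sites of
  any word of length $m$ differ within their first $i$ digits. A word
  all of whose sites coincide represents an element of length at most
  $1$. Therefore an element $u$ represented by a compressible word of
  length $m$ satisfies $\sum_{v\in X^i}|u@v|\le m-1$.

  Let $|g|\le n$, and cut a shortest word for $g$ into blocks of length
  $m$ and a shorter remainder. The number of $g$ for which at most
  $\varepsilon n/m$ blocks are compressible is at most
  \[(n+1)f(m)\,2^{n/m}\exp(\varepsilon n)f(m)^{\varepsilon n/m}
  \le\exp\big((2+3\log p)\varepsilon n+o(n)\big).\]
  All other $g$ satisfy $\sum_{v\in X^i}|g@v|\le(1-\varepsilon/m)n$. An
  element is determined by its action on $X^i$ and its sections there,
  so these other $g$ number at most
  $\exp(\omega(1-\varepsilon/m)n+o(n))$. If $\omega>0$, it follows that
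  $\omega\le(2+3\log p)\varepsilon$ for every $\varepsilon$, which is
  absurd.
\end{proof}

We need two combinatorial properties of incompressible words.

\begin{lem}\label{lem:heavy}
  Let $w$ be an incompressible word and $T\ge1$ an integer. Then at
  most $2|w|/T$ vertices $v$ satisfy $|w@v|>T$.
\end{lem}
\begin{proof}
  The number of these vertices is $\sum_y\sum_v1/|w@v|$, where $y$
  ranges over the sites of $w$, and $v$ over the prefixes of $y$ with
  $|w@v|>T$. Starting from the longest such prefix, the lengths $|w@v|$
  are at least $T,2T,4T,\dots$ by~\eqref{eq:half}. So each inner sum is
  at most $2/T$.
\end{proof}

A letter of $w$ is \emph{flanked at level $i$} if its site has a
neighbour at level $i$ whose cone contains both the site of an earlier
letter and the site of a later letter of $w$.

\begin{lem}\label{lem:flanked}
  There is $\tau<1$, depending only on $p$, with the following
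  property. Let $K\ge1$, and let $w$ be an incompressible word of
  length $n\ge(8p)^K$. Then all but at most $2\tau^Kn$ letters of $w$
  are flanked at $\delta K$ or more of the levels $1,\dots,K$.
\end{lem}
\begin{proof}
  Let $\Sigma_K(w)$ be the sum, over the letters of $w$, of $2^{-j}$,
  where $j$ is the number of levels among $1,\dots,K$ at which the
  letter is flanked. We claim that every incompressible word, of any
  length $n$, satisfies
  \begin{equation}\label{eq:flanked}
    \Sigma_K(w)\le(1-\delta)^Kn+(4p)^K.
  \end{equation}
  This is clear if $K=0$ or $n=0$.

  For the inductive step, choose $x\in X$ with $|w@x|\ge n/p$. Cut each
  of the $p$ words $w@x'$ into three pieces, according as the letters
  occur in $w$ before all letters of $w@x$, after all of them, or
  neither. Mark the middle piece of $w@x'$ whenever $e_{x-x'}\neq0$.
  The letters of marked pieces are flanked in $w$ at level $1$. Since
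  $w@x$ is incompressible, any two consecutive letters of $w@x$ are
  separated in it by a non-trivial power of $a$. They are thus
  separated in $w$ by a letter of a marked piece. So the marked pieces
  contain at least $n/p-1$ letters.

  A letter that is flanked at level $i$ in its piece is flanked at
  level $i+1$ in $w$. Applying~\eqref{eq:flanked} to the $3p$ pieces,
  we get
  \[\Sigma_{K+1}(w)\le(1-\delta)^K\Big(n-\frac{n/p-1}2\Big)+3p(4p)^K
  \le(1-\delta)^{K+1}n+(4p)^{K+1},\]
  which proves the claim.

  If $n\ge(8p)^K$, then~\eqref{eq:flanked} gives
  $\Sigma_K(w)\le2(1-\delta)^Kn$. The lemma follows with
  $\tau=2^\delta(1-\delta)<1$.
\end{proof}

\section{Chains}\label{sec:chains}
In this section and the next we assume $h>0$, in order to reach a
contradiction.

\subsection{Sections and outlines}
A \emph{chain} is a tuple $\bg=(g_1,\dots,g_M)$ of elements of $G$ such
that
\[\#\Lambda(g_1\cdots g_M)=|g_1|+\dots+|g_M|.\]
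This number is its \emph{length} $|\bg|$. Equivalently, a chain is
obtained by cutting an incompressible word into $M$ subwords, possibly
of length $0$. The \emph{section} of $\bg$ at $v$ is the chain
\[\bg@v=\big(g_1@v,\ g_2@v^{g_1},\ \dots,\ g_M@v^{g_1\cdots g_{M-1}}\big).\]

Let $T\ge1$ be an integer. The vertices $v$ with $|\bg@v|>T$ are
\emph{$T$-heavy}, and they form a finite subtree. A vertex is
\emph{$T$-terminal} if it is not $T$-heavy but all its proper prefixes
are. The \emph{$T$-outline} of $\bg$ consists of these two sets of
vertices, together with the activities and lengths of the entries of
$\bg@v$ for all $v$ in them. A chain is determined by its $T$-outline
and its sections at $T$-terminal vertices. These notions apply in
particular to a single incompressible element.

\begin{lem}\label{lem:outline}
  A chain of length $N$ has at most $1+2pN/T$ vertices that are
  $T$-heavy or $T$-terminal. The logarithm of the number of
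  $T$-outlines of chains of length $N$ with $M$ entries is at most
  \[(1+2pN/T)\log\big(2p^M(T+1)^M\big).\]
\end{lem}
\begin{proof}
  The first claim follows from Lemma~\ref{lem:heavy}. For the second,
  list the vertices in breadth-first order. Record for each of them
  whether it is heavy, the $M$ activities, and, if it is terminal, the
  $M$ lengths. No such record is a proper prefix of another. The
  lengths at heavy vertices are sums of recorded lengths.
\end{proof}

\subsection{Enclosed leaves}
The \emph{past} and the \emph{future} of a chain at time $t$ are the
sets
\[P_t=\Lambda\big((g_1\cdots g_{t-1})^{-1}\big),\qquad
F_t=\Lambda(g_t\cdots g_M).\]
They are the images under $g_1\cdots g_{t-1}$ of the sites of the
letters that come before $g_t$, and of the remaining sites,
respectively. Hence
\begin{equation}\label{eq:past}
  P_t\cap F_t=\emptyset,\qquad P_1=\emptyset,\qquad
  P_{t+1}=P_t^{g_t}\sqcup\Lambda(g_t^{-1}).
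\end{equation}

The next definition depends on two integers $L\ge2$ and $K\ge1$, which
will be chosen in that order.

\begin{defn}
  A \emph{leaf} of $g_t$ is an $L$-terminal vertex $v$ of the element
  $g_t$, and its \emph{weight} is $|g_t@v|$. The leaf is
  \emph{enclosed} in $\bg$ if every $y\in\Lambda(g_t)\cap vY$ has at
  least $\delta K/2$ neighbours, at levels $|v|+1,\dots,|v|+K$, whose
  cones meet both $P_t$ and $F_t$. We write $s(\bg)$ for the total
  weight of the enclosed leaves of $g_1,\dots,g_M$.
\end{defn}

The total weight of all leaves is $|\bg|$. We show that, at suitable
scales, the enclosed leaves make up a proportion of it that does not
depend on $L$ or $K$.

\begin{prop}\label{prop:scale}
  Let $L\ge2$. For every large enough $K$ there is an $M$ such that,
  for infinitely many $m$, there is a random chain $\bg\in(I_m)^M$ with
  \[H(\bg)\ge hMm\qquad\text{and}\qquad
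  \E\,s(\bg)\ge\frac{Mm}{10\log_2p}.\]
\end{prop}
\begin{proof}
  Set $R=(8p)^K$ and $M=R^{\lceil8\log_2p\rceil}$. Since $\log M$ is
  proportional to $K$, we may assume that $K$ is so large that
  $L\le\delta K/2\le M$ and
  \begin{equation}\label{eq:loss}
    \frac{2L}M+2L\tau^K(2\log_2M+1)\le\frac1{90\log_2p}.
  \end{equation}
  Let $J$ be large and $n=M^J$. Choose $g$ uniformly in $I_n$, and let
  $w$ be an incompressible word for $g$, selected by a fixed rule. For
  $0\le j\le J$, cut $w$ into consecutive \emph{$j$-blocks} of $M^j$
  letters, each cut being made immediately before a letter.

  \smallskip\emph{Choice of a scale.}
  Let $\ell$ be a letter of $w$. Its site, in its $j$-block, lies in
  the cone of a unique leaf of that block. We say that $\ell$ belongs
  to this leaf, and denote the level of the leaf by $d_j(\ell)$. Let
  $N_j(\ell)$ be the number of letters in the $(j+1)$-block of $\ell$
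  whose sites agree with that of $\ell$ in the first $d_j(\ell)$
  digits. This number depends only on the leaf. By~\eqref{eq:half} and
  $L\ge2$,
  \begin{equation}\label{eq:increment}
    d_{j+1}(\ell)-d_j(\ell)\le\log_2N_j(\ell).
  \end{equation}

  A $(j+1)$-block has at most $2M^{j+1}/T$ vertices that are $T$-heavy.
  Each of them corresponds to at most one leaf in each of the $M$
  sub-blocks. Therefore, for every integer $T\ge1$,
  \begin{equation}\label{eq:tail}
    \text{the proportion of letters with }N_j(\ell)>T\text{ is at most }2LM/T.
  \end{equation}
  Taking $T=2^rLM$ for $r\ge0$, we see that the average over $\ell$ of
  the positive part of $\log_2(N_j(\ell)/LM)$ is at most $3$.

  Let $q_j$ be the proportion of letters with $N_j(\ell)\ge R$.
  By~\eqref{eq:increment}, the average of $d_{j+1}-d_j$ is at most
  \[\log_2R+3+q_j\log_2(LM)\le\big(\tfrac14+2q_j\log_2p\big)\log_pM.\]
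  On the other hand $d_0=0$, and at most $Lp^i$ letters satisfy
  $d_J\le i$. So the average of $d_J$ is at least
  $\frac12\log_p(n/2L)$. Summing over $j$ gives
  \[\frac1J\sum_{j=0}^{J-1}q_j\ge\frac1{8\log_2p}-O(1/J),\]
  uniformly in $w$. Given any $j_0$, we can thus find $J$ and $j$ with
  $j_0\le j<J$ and $\E\,q_j\ge1/(9\log_2p)$.

  Put $m=M^j$. Choose a $(j+1)$-block $W$ of $w$ uniformly at random,
  and let $\bg$ be the chain formed by its $M$ sub-blocks. The chains
  of all $(j+1)$-blocks together determine $g$, so their entropies add
  up to at least $\log\#I_n\ge hn$. By concavity of entropy,
  $H(\bg)\ge hMm$.

  \smallskip\emph{Enclosed leaves.}
  Call a letter of $W$ \emph{exceptional} if its site has a prefix $u$
  such that $R\le|W@u|\le M^2$ and the letter is flanked in $W@u$ at
  fewer than $\delta K$ of the levels $1,\dots,K$. By~\eqref{eq:half},
  each site has at most $2\log_2M+1$ prefixes $u$ with
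  $R\le|W@u|\le M^2$. So the lengths of all these sections add up to at
  most $(2\log_2M+1)|W|$. By Lemma~\ref{lem:flanked}, the proportion of
  exceptional letters is at most $2\tau^K(2\log_2M+1)$.

  Let $v$ be a leaf of $g_t$ of positive weight, with
  $R\le N_j\le M^2$, to which no exceptional letter belongs. We check
  that $v$ is enclosed. Move all sites of $W$ by $g_1\cdots g_{t-1}$.
  Every $y\in\Lambda(g_t)\cap vY$ then has at least $\delta K$
  neighbours, at levels $|v|+1,\dots,|v|+K$, whose cones contain the
  sites of an earlier and of a later letter. These cones are disjoint
  subsets of $vY$, so at most $L$ of them meet $\Lambda(g_t)$. The
  others meet both $P_t$ and $F_t$, and they number at least
  $\delta K/2$.

  By~\eqref{eq:tail} with $T=M^2$, and by~\eqref{eq:loss}, we conclude
  \[\frac{\E\,s(\bg)}{Mm}\ge\E\,q_j-\frac1{90\log_2p}\ge\frac1{10\log_2p}.
  \qedhere\]
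\end{proof}

\section{Entropy}\label{sec:entropy}
We now show that enclosed leaves carry almost no entropy. We do so
first for chains with independent entries, and then with an error term
that measures the dependence.

\subsection{Independent entries}
\begin{prop}\label{prop:independent}
  For every $\varepsilon>0$ there are $L\ge2$, $K_0$ and $C_0$ with the
  following property. Let $K\ge K_0$ and $M\ge1$. Let
  $\bg=(g_1,\dots,g_M)$ be a random chain whose entries are independent
  and have non-random lengths $n_t$, and put $N=\sum n_t$. Then
  \[H(\bg)\le(h+\varepsilon)N-h\,\E\,s(\bg)+C_0M.\]
\end{prop}
\begin{proof}
  Choose $\eta>0$ with $2\eta+3\eta(h+\eta)\le\varepsilon$. Choose
  $C_1\ge0$ such that $\log\#I_l\le(h+\eta)l+C_1$ for all $l\ge0$.
  Finally choose $L\ge2$ so large that
  \[C_0:=\log\big(6p(L+1)\big)+C_1\quad\text{satisfies}\quad2pC_0/L\le\eta.\]
  The constant $K_0$ will be chosen in Step~3.

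  \smallskip\emph{Step 1: the energy estimate.}
  Define finitely supported functions $\pi_t:Y\to[0,1]$ by
  \[\pi_t(y)=\Prob(y\in P_t).\]
  Let $G$ act isometrically on $\ell^2(Y)$ by $\pi^g(y^g)=\pi(y)$.
  Since $P_t$ is independent of $g_t$, equation~\eqref{eq:past} gives
  $\pi_{t+1}=\E\,\pi_t^{g_t}+\nu_t$, where $\nu_t\ge0$ has total mass
  $n_t$. Both $\pi_{t+1}$ and $\E\,\pi_t^{g_t}$ are bounded by $1$, so
  $\|\pi_{t+1}\|^2\le\|\E\,\pi_t^{g_t}\|^2+2n_t$. The variance
  \[\Delta_t=\E\big\|\pi_t^{g_t}-\E\,\pi_t^{g_t}\big\|^2
  =\|\pi_t\|^2-\|\E\,\pi_t^{g_t}\|^2\]
  is therefore at most $\|\pi_t\|^2-\|\pi_{t+1}\|^2+2n_t$. As
  $\pi_1=0$, we obtain
  \begin{equation}\label{eq:energy}
    \sum_{t=1}^M\Delta_t\le2N.
  \end{equation}

  \smallskip\emph{Step 2: rigid sections.}
  Fix $t$. Call a vertex $u$ \emph{open} if $\pi_t$ vanishes at some
  point of $uXo$. Set
  \[\alpha(u)=\begin{cases}
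    \Prob(P_t\cap uY\neq\emptyset)&\text{if $u$ is open},\\
    0&\text{otherwise}.\end{cases}\]
  By~\eqref{eq:first}, the set $P_t$ meets $uXo$ whenever it meets
  $uY$. Hence
  \begin{equation}\label{eq:oscillation}
    \max_{uXo}\pi_t-\min_{uXo}\pi_t\ge\alpha(u)/p.
  \end{equation}
  If $F_t$ meets $uY$ in some outcome, then $u$ is open. Indeed $F_t$
  then contains a point of $uXo$, by~\eqref{eq:first}. The function
  $\pi_t$ vanishes at that point, because $P_t$ and $F_t$ are
  independent and always disjoint.

  Let $v$ be a vertex, and let $U$ be incompressible of length at most
  $L$. Say that $U$ is \emph{rigid at $v$} if
  \[\sum_u\alpha(vu)\ge\eta\delta K/2\quad\text{for every }y\in\Lambda(U),\]
  where $u$ ranges over the neighbours of $y$ at levels $1,\dots,K$.
  This is a non-random property of $t$, $v$ and $U$.

  Condition on $g_t$, and let $v$ be a leaf of $g_t$ at which $g_t@v$
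  is not rigid. Take a point $y$ violating the inequality. The expected
  number of $u$ as above such that $vu$ is open and $P_t$ meets $vuY$
  is less than $\eta\delta K/2$. If $v$ is enclosed, that number is at
  least $\delta K/2$. So $v$ is enclosed with probability at most
  $\eta$. Let $r_t$ be the expected total weight of the leaves $v$ of
  $g_t$ at which $g_t@v$ is rigid. We have shown
  \begin{equation}\label{eq:rigid}
    \E\,s(\bg)\le\sum_tr_t+\eta N.
  \end{equation}

  \smallskip\emph{Step 3: distinct rigid sections are far apart.}
  We claim that there is a $K_0$, depending only on $G$, $L$ and
  $\eta$, such that the following holds for $K\ge K_0$. If $U\neq U'$
  have the same activity and are both rigid at $v$, then $k=U'U^{-1}$
  satisfies
  \begin{equation}\label{eq:far}
    \sum_{z\in Y}\big(\pi_t(vz)-\pi_t(vz^k)\big)^2\ge\Gamma:=4L/\eta^2.
  \end{equation}

  Take $y$ and $r$ from Lemma~\ref{lem:germ}, and put
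  $\beta=\Phi(k^r,y)\neq0$. There is an $i_0$ such that $y_{i+1}=0$ and
  $k^r@(y_1\dots y_i)=b^\beta$ for all $i\ge i_0$. There are finitely
  many pairs $U,U'$ of length at most $L$. So some constant $C_2$,
  depending only on $G$ and $L$, bounds both $i_0$ and the order of
  $k$.

  Let $u$ be a neighbour of $y$ at a level greater than $i_0$. Then
  $k^r$ fixes $u$, and $k^r@u=a^{\beta e_c}$ for some $c$ with
  $e_c\neq0$. Since $p$ is prime, $uXo$ is contained in a single orbit
  of $k$. This orbit has at most $C_2$ points.
  By~\eqref{eq:oscillation} and the Cauchy--Schwarz inequality, it
  contributes at least $\alpha(vu)^2/(p^2C_2)$ to the sum
  in~\eqref{eq:far}. The sets $uXo$ are disjoint, so each orbit arises
  from at most $C_2$ neighbours.

  There are at most $pK$ neighbours of $y$ at levels $i_0+1,\dots,K$.
  As $y$ lies in $\Lambda(U)$ or $\Lambda(U')$, rigidity shows that
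  their values $\alpha(vu)$ add up to at least $\eta\delta K/2-pC_2$.
  For large $K$, the sum in~\eqref{eq:far} is therefore at least
  \[\frac{(\eta\delta K/2-pC_2)^2}{p^3C_2^2K}.\]
  This tends to infinity with $K$, which proves the claim.

  \smallskip\emph{Step 4: counting.}
  Let $Z$ be the $L$-outline of $g_t$. Let $g'_t$ be a copy of $g_t$
  that has the same outline and is conditionally independent of $g_t$
  given $Z$. Conditioning does not increase the mean variance, so
  \[\E\sum_{z\in Y}\Big(\pi_t(z)-\pi_t\big(z^{g'_tg_t^{-1}}\big)\Big)^2
  =\E\big\|\pi_t^{g'_t}-\pi_t^{g_t}\big\|^2\le2\Delta_t.\]
  The elements $g_t$ and $g'_t$ have the same leaves and map them to
  the same vertices. Thus $g'_tg_t^{-1}$ fixes each leaf $v$. Its
  section there is $U'U^{-1}$, where $U=g_t@v$ and $U'=g'_t@v$ have the
  same activity. Let $\gamma_v$ be the probability, given $Z$, that $U$
  and $U'$ are distinct and both rigid at $v$. The cones of the leaves
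  are disjoint, so~\eqref{eq:far} gives
  \begin{equation}\label{eq:gamma}
    \E\sum_v\gamma_v\le2\Delta_t/\Gamma.
  \end{equation}

  Fix a value of $Z$ and a leaf $v$, of weight $l$. Let $q$ be the
  conditional probability that $U$ is rigid. Let $q'$ be the
  conditional probability that $U$ is rigid but differs from a chosen
  most likely rigid value, with $q'=0$ if $q=0$. Then
  $\gamma_v\ge qq'\ge(q')^2$, whence $q'\le\eta+\gamma_v/\eta$.

  To specify $U$, we say whether it is non-rigid, the chosen rigid
  value, or another rigid value. In the first and last cases we also
  name it in $I_l$. Its conditional entropy is thus at most
  \[\log3+(1-q+q')\log\#I_l\le
  \log3+C_1+(h+\eta)\big(l-ql+\eta l+L\gamma_v/\eta\big).\]
  We sum over the leaves, average over $Z$, and add $H(Z)$. By
  Lemma~\ref{lem:outline} and~\eqref{eq:gamma},
  \[H(g_t)\le\Big(1+\frac{2pn_t}L\Big)C_0
  +(h+\eta)\Big(n_t-r_t+\eta n_t+\frac{2L\Delta_t}{\eta\Gamma}\Big).\]
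  We now sum over $t$ and use~\eqref{eq:energy}, \eqref{eq:rigid} and
  the value of $\Gamma$:
  \[H(\bg)\le C_0M+\eta N+(h+\eta)\big(N-\E\,s(\bg)+3\eta N\big).\]
  The proposition follows from the choice of $\eta$.
\end{proof}

\subsection{Dependent entries}
The \emph{total correlation} of a random tuple $\bg$ is
\[D(\bg)=\sum_tH(g_t)-H(\bg).\]
It is non-negative, and it vanishes precisely when the entries are
independent. We write $D(\bg\mid Z)$ for the mean total correlation of
the conditional laws of $\bg$ given $Z$. If
$\mathbf f=(f_1,\dots,f_M)$, where each $f_t$ is a function of $g_t$
alone, then
\begin{equation}\label{eq:chainrule}
  D(\bg)\ge D(\mathbf f)+D(\bg\mid\mathbf f).
\end{equation}
Indeed $D(\bg)-D(\mathbf f)=\sum_tH(g_t\mid f_t)-H(\bg\mid\mathbf f)$,
and $H(g_t\mid f_t)\ge H(g_t\mid\mathbf f)$.

The essential point of the next statement is that $\lambda$ does not
depend on $m$.

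\begin{prop}\label{prop:dependent}
  Let $\varepsilon$, $L$ and $K\ge K_0$ be as in
  Proposition~\ref{prop:independent}, and let $M\ge1$. There is a
  $\lambda\ge0$ such that, for all large enough $m$, every random chain
  $\bg\in(I_m)^M$ satisfies
  \[H(\bg)\le(h+2\varepsilon)Mm-h\,\E\,s(\bg)+\lambda D(\bg).\]
\end{prop}
\begin{proof}
  Put $N=Mm$ and $B(T)=\log(2p^M(T+1)^M)+C_0M+1$. Fix an integer $T$ so
  large that
  \begin{equation}\label{eq:T}
    \big(2pB(T)+2hLM\big)/T\le\varepsilon/2.
  \end{equation}

  \smallskip\emph{Short chains.}
  Fix lengths $n_1,\dots,n_M$ with sum $n\le T$. The laws of random
  chains $\xi$ with these lengths form a finite-dimensional simplex. On
  it, the functions $D(\xi)$ and
  \[\varphi(\xi)=H(\xi)-(h+\varepsilon)n+h\,\E\,s(\xi)-C_0M\]
  are continuous. By Proposition~\ref{prop:independent}, we have
  $\varphi\le0$ wherever $D=0$. So $D$ is bounded away from $0$ on the
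  compact set $\{\varphi\ge1\}$. There are finitely many choices of
  lengths, so there is a single $\lambda\ge0$ such that
  \begin{equation}\label{eq:short}
    H(\xi)\le(h+\varepsilon)n-h\,\E\,s(\xi)+C_0M+1+\lambda D(\xi)
  \end{equation}
  for all these random chains.

  \smallskip\emph{Decomposing a long chain.}
  Let $Z$ be the $T$-outline of $\bg$, and reveal it one level at a
  time. Once the earlier levels are known, so are the vertices $v$ of
  the outline at the next level, and so are their images
  $v^{g_1\cdots g_{t-1}}$. What is revealed next is therefore a tuple
  of functions of the individual entries $g_t$. Repeated use
  of~\eqref{eq:chainrule} gives $D(\bg\mid Z)\le D(\bg)$.

  Condition on a value of $Z$. Let $v_1,\dots,v_r$ be the $T$-terminal
  vertices, and put $\xi_i=\bg@v_i$. The $t$th entry of $\xi_i$ has
  non-random length, and it is a function of $g_t$. The chains $\xi_i$
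  determine $\bg$. For the conditioned law, the chain rule
  and~\eqref{eq:chainrule} therefore give
  \[H(\bg)=\sum_iH(\xi_i\mid\xi_1,\dots,\xi_{i-1}),\qquad
  D(\bg)\ge\sum_iD(\xi_i\mid\xi_1,\dots,\xi_{i-1}).\]
  Apply~\eqref{eq:short} to each conditional law of each $\xi_i$, sum
  over $i$, average over $Z$, and add $H(Z)$. The lengths of the
  $\xi_i$ add up to $N$. By Lemma~\ref{lem:outline}, the original law
  thus satisfies
  \[H(\bg)\le(h+\varepsilon)N-h\,\E\sum_is(\xi_i)
  +(1+2pN/T)B(T)+\lambda D(\bg).\]

  It remains to compare $s(\bg)$ with $\sum_is(\xi_i)$. Let $v$ be a
  leaf of $g_t$, and consider its preimage under $g_1\cdots g_{t-1}$.
  The leaves whose preimage is $T$-heavy have total weight at most
  $LM\cdot2N/T$, by Lemma~\ref{lem:heavy}. For every other leaf, the
  preimage has some $v_i$ as a prefix. Then $v$ corresponds to a leaf
  of the $t$th entry of $\xi_i$, of the same weight. Being enclosed
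  depends only on the traces of $\Lambda(g_t)$, $P_t$ and $F_t$ on
  $vY$, so it is preserved by this correspondence. Hence
  \[s(\bg)\le\sum_is(\xi_i)+2LMN/T.\]
  By~\eqref{eq:T}, the proposition holds as soon as
  $B(T)\le\varepsilon N/2$.
\end{proof}

\section{Growth of GGS groups}\label{sec:growth}
\subsection{Torsion groups}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
  Suppose that $h>0$, and put $\varepsilon=h/(30\log_2p)$. Take $L$ and
  $K_0$ from Proposition~\ref{prop:independent}. Take $K\ge K_0$ and
  $M$ from Proposition~\ref{prop:scale}, and then $\lambda$ from
  Proposition~\ref{prop:dependent}.

  For infinitely many $m$, Proposition~\ref{prop:scale} provides a
  random chain $\bg\in(I_m)^M$ with $H(\bg)\ge hMm$ and
  $h\,\E\,s(\bg)\ge3\varepsilon Mm$. By the definition of $h$,
  \[D(\bg)\le M\log\#I_m-hMm=o(m).\]
  Proposition~\ref{prop:dependent} now gives
  \[hMm\le H(\bg)\le(h-\varepsilon)Mm+o(m),\]
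  which fails for large $m$. Therefore $h\le0$, and $G$ has
  subexponential growth by Proposition~\ref{prop:reduction}.

  The group $G$ is infinite, because the stabilizer of the first level
  is a proper subgroup that maps onto $G$ under $g\mapsto g@0$. An
  infinite, finitely generated torsion group is not virtually
  nilpotent. So the growth of $G$ is not polynomially bounded, by
  Gromov's theorem~\cite{gromov}.
\end{proof}

\subsection{The constant vector}\label{ss:constant}
We now drop the assumption $\sum e_x=0$. The following observation is
elementary, and may well be known. It completes the proof of
Corollary~\ref{cor:ternary}.

\begin{prop}\label{prop:constant}
  If $e=(1,\dots,1)$, then the $p-1$ elements
  $u_\beta=b^\beta a^{-\beta}$, for $\beta\neq0$, freely generate a
  free monoid. In particular, $G$ has exponential growth.
\end{prop}
\begin{proof}
  For $g\in G$ and $x\in X$, set $g\star x=a^{-x}(g@x)a^{x^g}$. Then
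  $(gg')\star x=(g\star x)(g'\star x^g)$. One computes
  $u_\beta\star0=u_\beta$, and $u_\beta\star x=1$ for $x\neq0$. So the
  factors of a formal product $W$ of the $u_\beta$ are distributed
  among the formal products $W\star x$. The first factor of $W$ is the
  first factor of $W\star0$, and consecutive factors go to different
  $x$.

  Suppose that distinct formal products $W,W'$ are equal in $G$, and
  choose them with as few factors in total as possible. The elements
  $1,u_1,\dots,u_{p-1}$ have distinct activities, so one of $W,W'$ has
  at least two factors. The products $W\star0$ and $W'\star0$ are equal
  in $G$ and have fewer factors in total, so they are formally equal.
  Hence $W$ and $W'$ begin with the same factor. Cancelling it
  contradicts minimality.
\end{proof}

\begin{question}
  Does a torsion GGS group have only finitely many incompressible
  elements? Is its growth bounded by $\exp(n^\alpha)$ for some
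  $\alpha<1$?
\end{question}

\begin{question}
  For $p\ge5$, does every GGS group with non-constant defining vector
  have intermediate growth?
\end{question}

\end{document}
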